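\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\low}{\operatorname{low}}
\title{Minimum Cut in Linear Work and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm for exact global minimum cut in undirected graphs with nonnegative real capacities. On $n$ vertices and $m$ edges it uses $O(m+n)$ work and polylogarithmic depth, so on one processor it runs in linear time. It only compares, adds, and subtracts capacities, and it succeeds with probability at least two thirds.

The main ingredient is a sampler for a nearly optimal spanning-tree packing. Let $\sigma$ be the value of a maximum fractional packing, and fix $\varepsilon>0$. In linear work the sampler returns a spanning tree that, apart from an event of probability $\varepsilon$, contains each edge $e$ with probability at most $(1+\varepsilon)c_e/\sigma$. It also yields a linear-work $(1+\varepsilon)$-approximation of $\sigma$.
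\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
A global minimum cut is a cheapest set of edges whose removal disconnects a weighted undirected graph. Karger divided its computation into two tasks~\cite{Karger2000}. The first is to draw a spanning tree that is likely to cross a minimum cut at most twice. The second is to find the cut from that tree. Gholami and Hajiaghayi recently solved the second task in linear time and the first in $(m+n)2^{O(\log^*n)}$ time~\cite{GH2026}. Each level of their recursion scans all edges and loses a constant factor of success probability. Their algorithm is sequential, and the best known parallel work bound on sparse graphs is $O(m\log^2n)$~\cite{AB2021}.

We remove both losses, and we carry out both tasks in parallel.

\begin{theorem}[Minimum cut]\label{thm:cut}
Given an undirected multigraph with $n\ge2$ vertices and $m$ edges of nonnegative real capacity, a global minimum cut can be found with probability at least two thirds in worst-case work $O(m+n)$ and polylogarithmic depth. Every run returns some cut together with its exact capacity.
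\end{theorem}

The model is a concurrent-read concurrent-write PRAM. Capacities are accessed only by comparison, addition, and subtraction, while indices occupy ordinary words. Section~\ref{sec:prelim} gives the details. Repetition yields high probability with $O((m+n)\log n)$ work.

The tree comes from a more general statement. The \emph{ratio} of a partition of the vertices into $k\ge2$ parts is the capacity between different parts, divided by $k-1$. The \emph{strength} $\sigma$ is the least ratio. By the theorem of Tutte and Nash-Williams, $\sigma$ is the value of a maximum fractional packing of spanning trees~\cite{Tutte1961,NW1961}. A tree drawn from that packing contains an edge of capacity $c_e$ with probability at most $c_e/\sigma$. No distribution achieves a denominator larger than $\sigma$ on all edges, because every spanning tree has at least $k-1$ edges across an optimal partition. We approach this bound without constructing a packing.

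\begin{theorem}[Tree sampling]\label{thm:tree}
Fix $0<\varepsilon<1$. Given a connected multigraph with $n\ge2$ vertices and $m$ edges of positive real capacity, a randomized algorithm returns a spanning tree $T$ in worst-case work $O_\varepsilon(m)$ and polylogarithmic depth. There is an event $\cE$ of probability at least $1-\varepsilon$ such that every edge $e$ satisfies
\[
 \Pr[e\in T\text{ and }\cE]\le(1+\varepsilon)\,c_e/\sigma .
\]
\end{theorem}

\begin{theorem}[Strength]\label{thm:strength}
Fix $0<\varepsilon<1$. On the same inputs and within the same bounds, a randomized algorithm returns a partition whose ratio is at most $(1+\varepsilon)\sigma$ with probability at least two thirds.
\end{theorem}

All three guarantees are Monte Carlo. We do not obtain linear work with high probability, and we do not optimize the exponent of the depth. We also leave open the other question raised by~\cite{GH2026}, whether undirected shortest paths can be computed in linear time.

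\subsection{Related Work}\label{sec:related}
\paragraph{Sequential minimum cut.}
Karger's algorithm takes $O(m\log^3n)$ time~\cite{Karger2000}, and Gawrychowski, Mozes, and Weimann reduced this to $O(m\log^2n)$~\cite{GMW2024}. Both succeed with high probability. Henzinger, Li, Rao, and Wang gave a deterministic near-linear algorithm~\cite{HLRW2024}.

The closest work is~\cite{GH2026}. The version we build on proves the bounds $O_h(m+n\log^{(h)}n)$ for each fixed $h$ and $(m+n)2^{O(\log^*n)}$. It charges for each random bit, whereas we charge for each random word. Its arXiv record is also listed under the title \emph{Linear Minimum Cut and Near-Linear Single-Source Shortest Paths}. In view of that title, we claim no priority for the one-processor case of Theorem~\ref{thm:cut}. Our proof of that case is included in full. To our knowledge, the parallel bound and Theorems~\ref{thm:tree} and~\ref{thm:strength} are new.

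\paragraph{Parallel minimum cut and tree packing.}
Geissmann and Gianinazzi first combined near-linear work with polylogarithmic depth~\cite{GG2018}. Table~\ref{tab:bounds} lists the later improvements. These algorithms compute an approximate packing on a sampled graph. For the packing value itself, Chekuri and Quanrud gave a deterministic $(1+\varepsilon)$-approximation in $O(m\varepsilon^{-2}\log^{O(1)}n)$ time~\cite{CQ2017}.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Algorithm & Work & Depth & Success\\
\midrule
Geissmann and Gianinazzi~\cite{GG2018} & $O(m\log^4n)$ & $O(\log^3n)$ & high probability\\
Anderson and Blelloch~\cite{AB2021} & $O(m\log^2n)$ & $O(\log^3n)$ & high probability\\
L\'opez-Mart\'inez et al.~\cite{LMN2021} & $O(m\log n+n^{1+\varepsilon})$ & $O(\log^3n)$ & high probability\\
Gholami and Hajiaghayi~\cite{GH2026} & $m\,2^{O(\log^*n)}$ & sequential & $2/3$\\
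This paper & $O(m)$ & polylogarithmic & $2/3$\\
This paper, repeated & $O(m\log n)$ & polylogarithmic & high probability\\
\bottomrule
\end{tabular}
\caption{Exact minimum cut in connected weighted graphs. In the third row, $\varepsilon>0$ is fixed.}
\label{tab:bounds}
\end{table}

\paragraph{Ideas taken from earlier work.}
From~\cite{GH2026} we take the plan of inserting random edges into nested forests, choosing one forest at random, and contracting it. We also use their ratio coins, their grouping of weights by rank, their geometric priorities, their sampling rate in Lemma~\ref{lem:fixed}, and the path case of their inequality in Lemma~\ref{lem:interval}. Measuring progress by the remaining capacity goes back to Matula~\cite{Matula1993}. The labels in Lemma~\ref{lem:order} are the ear labels of Maon, Schieber, and Vishkin~\cite{MSV1986}. Sorting short keys packed into words is a standard technique~\cite{AH1997}. The new ingredients are the stopping rule analyzed in Lemma~\ref{lem:round}, the maintenance of the quotient in Section~\ref{sec:weighted}, and the reduction from a tree to a vertex order.

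\subsection{Technical Overview}\label{sec:overview}
We build the tree in rounds. Each round chooses a forest in the current quotient and contracts it. An edge is \emph{closed} once its endpoints have been contracted together, and it is \emph{open} before that.

\paragraph{Why do the rounds not accumulate error?}
A light chord of a long heavy cycle stays open for $\Theta(\log n)$ rounds. If every round could select it with probability about $c_e/\sigma$, its total probability would be too large by a logarithmic factor. We insert random edges into a sequence of forests and choose a random index $i$. We stop at a time that grows linearly with $i$, shifted by a random offset. A telescoping sum then shows that $e$ is selected with probability about $c_e/\sigma$ \emph{times the probability that this round closes $e$}, up to a small additive error. An edge closes only once, so the main terms sum to about $c_e/\sigma$. The errors are summable if round $j$ uses polynomially many forests in $j$. We can afford this because the expected open capacity decreases geometrically.

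\paragraph{Which edges are still open?}
With real capacities, the number of open edges need not decrease with their total capacity. We therefore cannot scan them in every round. We lay out the adjacency lists once, in the preorder of a maximum spanning tree. The components of polylogarithmic volume then occupy a geometrically decreasing number of intervals in this array. An edge closed inside such a component appears twice in its intervals. We detect these repetitions using short fingerprints, many to a word. Once only $m/\log^{O(1)}m$ components remain, a sampled unweighted graph completes the tree.

\paragraph{From a tree to an interval.}
Suppose the tree crosses a minimum cut twice. An ear decomposition of the tree and a sparse sample gives, with constant probability, a vertex order in which one shore is an interval. A shortest optimal interval is a node of the Cartesian tree of the prefix cuts. All nodes of that tree can be evaluated together.

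\section{Preliminaries}\label{sec:prelim}
\paragraph{Cuts and partitions.}
We discard loops and edges of capacity zero. If the remaining graph is disconnected, any component is a minimum cut. We therefore assume that $G=(V,E)$ is connected and has positive capacities, so $m\ge n-1$. For $S\subseteq V$, let $d(S)$ be the capacity of the edges with exactly one endpoint in $S$. Let $\lambda$ be the minimum of $d$ on nonempty proper subsets. The capacity across a partition is half the sum of $d$ over its parts. Hence
\begin{equation}\label{eq:sigma}
 \lambda/2\le\sigma\le\lambda .
\end{equation}
We regard a partition of a quotient of $G$ as a partition of $V$. In a rooted tree $T$, the set $T_v$ consists of $v$ and its descendants. A graph edge \emph{covers} the edges of the tree path between its endpoints. Logarithms have base two.

\paragraph{Computational model.}
A real register supports copying, comparison, addition, and subtraction at unit cost. It is multiplied by a positive integer $r$ using $O(1+\log r)$ additions. Words have $\Theta(\log(m+n))$ bits and support integer arithmetic, shifts, bit operations, and addressing. A uniformly random word costs one operation. \emph{Polylogarithmic} means $O(\log^C(m+n))$ for an absolute constant $C$. Constant factors may depend on $\varepsilon$. Independent sequential tasks are advanced in step, and finished tasks are removed by prefix sums, so their work is proportional to the sum of their lengths.

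\paragraph{Parallel primitives.}
Each of the following takes expected work linear in its input size and expected polylogarithmic depth.
\begin{enumerate}
\item Prefix sums, selection by rank, and the Euler-tour computations on a forest, namely rooting, depths, subtree sums, and preorder for a given order of children~\cite{JaJa1992}.
\item Sorting $p$ records with integer keys in $\{1,\dots,r\}$, where the input size is $p+r$~\cite{RR1989}. We do not need stability. This lets us group and sum by key.
\item Minimum or maximum spanning forests by comparisons, and hence connected components and contraction~\cite{CKT1996}.
\item Preprocessing for constant-time lowest common ancestor queries~\cite{SV1988}, all nearest smaller values, and preprocessing for constant-time range minima~\cite{BSV1993}.
\end{enumerate}
Suppose the vertices of $G$ are among the nodes of a rooted tree of size $O(n)$. For each edge, add its capacity at both endpoints and subtract twice its capacity at their lowest common ancestor. The subtree sum at a node is then $d(S)$, where $S$ is the set of graph vertices in its subtree. We call this $O(m)$-work computation \emph{evaluating} the tree.

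\paragraph{Caps.}
We first prove expected bounds. Afterwards we stop any run whose work or depth exceeds a large constant times the corresponding bound, and return a valid default answer. By Markov's inequality, this happens with an arbitrarily small constant probability. All other probability statements refer to the uncapped process.

\subsection{Weighted Draws}
Given registers $0\le x\le y$ with $y>0$, a \emph{ratio coin} comes up heads with probability $x/y$. Generate the binary digits of $x/y$ by doubling and subtraction, and compare them with fair bits until the first difference. The number of steps is geometric with mean two.

\begin{lemma}\label{lem:draw}
Let $x_1,\dots,x_p$ be nonnegative registers with positive sum $X$, where $p=O(m)$. After expected $O(p)$ work and polylogarithmic depth, independent indices with probabilities $x_i/X$ can be drawn in expected constant time each.
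\end{lemma}
\begin{proof}
Pad with zeros so that $p$ is a power of two. Repeated median selection splits the weights, from largest to smallest, into groups of sizes $1,1,2,4,\dots$. Let group $g$ have size $s_g$ and maximum $u_g$. Put $y_g=s_gu_g$ and $Y=\sum_gy_g$. Except in the first group, $y_g$ is at most twice the weight of the preceding group. Thus $Y\le3X$.

Compute the integers $a_g=\lceil py_g/Y\rceil$ by binary search, and store the registers $py_g$ and $a_gY$. This takes $O(1+\log^3p)$ operations. Build a table with $a_g$ copies of $g$. Its length $Z$ is at most $2p$.

An attempt picks a uniform table entry $g$ and continues with probability $py_g/(a_gY)$. It then picks a uniform member $i$ of the group and accepts it with probability $x_i/u_g$. The attempt outputs $i$ with probability $px_i/(ZY)$. These probabilities are proportional to the weights and sum to at least $1/6$. Repeat until an attempt succeeds.
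\end{proof}

\section{From a Spanning Tree to a Minimum Cut}\label{sec:fixed}
\subsection{Cuts That Are Intervals}
Fix a vertex order $v_1,\dots,v_n$, and write $(i,j]=\{v_{i+1},\dots,v_j\}$ and $A_i=d((0,i])$. The \emph{Cartesian tree} has root $(0,n]$. A node $(i,j]$ with $j-i\ge2$ has children $(i,g]$ and $(g,j]$, where $g$ minimizes the pair $(A_g,g)$ over $i<g<j$.

\begin{lemma}\label{lem:interval}
If a shore of some minimum cut is an interval of the order, then a nonroot node of the Cartesian tree is a shore of a minimum cut. The best nonroot node can be found in expected $O(m)$ work and polylogarithmic depth.
\end{lemma}
\begin{proof}
Let $S=(i,j]$ be a shortest interval that is a shore of a minimum cut. For $i<g<j$, put $P=(0,i]$, $L=(i,g]$, $R=(g,j]$, and $Z=(j,n]$. Write $c(\cdot,\cdot)$ for the capacity between two sets. Since $R$ is shorter than $S$,
\[
 0<d(R)-d(S)=c(L,R)-c(L,P)-c(L,Z).
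\]
Therefore $A_g-A_i=c(L,R)+c(L,Z)-c(L,P)>0$. Symmetrically, $A_g>A_j$.

Consider the lowest node containing $S$. If it is larger than $S$, then $i$ or $j$ is one of its possible splitting positions. Its actual splitting position is then not strictly between $i$ and $j$, so one of its children contains $S$. This is a contradiction, and $S$ is a node.

Evaluating the path $v_1,\dots,v_n$ gives all $A_i$. The parent of a splitting position is the larger of its two nearest smaller values. The parent of a leaf is the larger of its adjacent positions. Build the Cartesian tree by these rules and evaluate it.
\end{proof}

\subsection{Ordering the Vertices}
Let $T$ be a rooted spanning tree and let $X\subseteq E$. Order $X$ by the depth of the lowest common ancestor of the endpoints, breaking ties by index. Let $\low(v)$ be the least edge of $X$ with an endpoint in $T_v$, or $+\infty$ if there is none. Call $v$ \emph{covered} if some edge of $X$ covers its parent edge. An edge with an endpoint in $T_v$ covers that parent edge exactly when its lowest common ancestor is above $v$. Thus $v$ is covered exactly when $\low(v)$ has this property, and then $\low(v)$ is the least edge of $X$ covering the parent edge.

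Fix $a=xy\in X$. The covered vertices with label $a$ lie on the tree path of $a$, strictly below its top. Labels can only decrease towards the root. These vertices therefore form two vertical chains $C_x$ and $C_y$, each either empty or having $x$, respectively $y$, as its lowest vertex. If exactly one chain is nonempty, let $\Pi_a$ list it from top to bottom. If both are nonempty, let $\Pi_a$ list $C_x$ from top to bottom and then $C_y$ from bottom to top. Every uncovered vertex, including the root, forms a list by itself.

Define new parents as follows. The first vertex of a list keeps its parent in $T$. Every other vertex takes its predecessor in the list. The proof below shows that this gives a tree $T'$. Take the preorder of $T'$ in which the list successor of a vertex is its last child.

\begin{lemma}\label{lem:order}
This order is well defined and takes expected $O(m)$ work and polylogarithmic depth. Suppose two distinct tree edges $e,f$ are covered by the same nonempty subset of $X$. Let $S$ avoid the root and be crossed by exactly the tree edges $e,f$. Then $S$ is an interval of the order.
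\end{lemma}
\begin{proof}
Rank the lists by label. For equal labels, put uncovered vertices first, in order of depth. Let $u$ be a nonroot vertex that is first in its list, and let $p$ be its parent. We have $\low(p)\le\low(u)$. Suppose equality holds. If $u$ is covered, then $p$ is uncovered, since otherwise it would extend the chain of $u$. If $u$ is uncovered, then so is $p$, and $p$ has smaller depth. In every case the list of $p$ has smaller rank. Following the new parents therefore leads to the root, and $T'$ is a spanning tree.

Every edge of $T'$ belongs to $T$ or to $X$. No edge of $X$ crosses $S$, since none covers exactly one of $e,f$. Thus only $e$ and $f$ can cross $S$ in $T'$.

The lower endpoints of $e$ and $f$ in $T$ are covered and have the same label $a$. The parent edge in $T$ of a vertex of $\Pi_a$ is of one of three kinds. It joins consecutive vertices of $\Pi_a$, or it enters the first vertex, or it leaves the top of the second chain and is absent from $T'$. Consequently $S=T'_u$ or $S=T'_u\setminus T'_{u'}$, where $u$ precedes $u'$ in $\Pi_a$. Since successors are visited last, $T'_{u'}$ is a suffix of the interval $T'_u$. In both cases $S$ is an interval.

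The labels are range minima over the preorder of $T$. Both chains of $xy$ are nonempty exactly when $x$ and $y$ are covered with label $xy$, and an ancestor test tells a vertex which chain contains it. All new parents are thus assigned in constant work per vertex.
\end{proof}

\subsection{Choosing the Sample}
Evaluate $T$, and let $\mu$ be the least value $d(T_v)$ at a nonroot vertex. Put each edge $a$ into $X$ independently with probability $\min\{1,c_a/(2\mu)\}$. Apply Lemma~\ref{lem:order} and then Lemma~\ref{lem:interval}. Return the better of the resulting cut and a subtree of value $\mu$.

\begin{lemma}\label{lem:fixed}
This procedure takes expected $O(m)$ work and polylogarithmic depth. If $T$ crosses some minimum cut at most twice, it returns a minimum cut with probability at least $1/10$.
\end{lemma}
\begin{proof}
The bounds follow from the two preceding lemmas. If $\mu=\lambda$, the subtree is optimal. Otherwise $\lambda<\mu$, and the given cut is crossed by exactly two tree edges $e,f$. Its edges are those covering exactly one of $e,f$. Let $J$ be the set of edges covering both. Each tree edge is covered by capacity at least $\mu$, so $\lambda\ge2\mu-2c(J)$ and $c(J)>\mu/2$.

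The sample avoids the cut with probability at least $1-\lambda/(2\mu)>1/2$. Independently, it meets $J$ with probability at least $1-\exp(-1/4)>1/5$. When both events occur, Lemma~\ref{lem:order} makes a shore of the cut an interval, and Lemma~\ref{lem:interval} applies.
\end{proof}

\section{One Round of Nested Forests}\label{sec:round}
From now on, $\delta$ is the largest power of two that is at most $\varepsilon/32$.

\subsection{The Stopping Rule}
Consider initially empty forests $F_1,F_2,\dots$ on a common vertex set. To \emph{insert} an edge, add a copy of it to the first forest in which its endpoints are disconnected. A forest \emph{closes} an edge if it connects the endpoints. Every edge of $F_i$ is closed by $F_{i-1}$, so every edge closed by $F_i$ is closed by all earlier forests.

\begin{algorithm}[ht]
\caption{\textsc{Round}$(Q,q)$}\label{alg:round}
\KwIn{A loopless multigraph $Q$, not necessarily connected, with $N$ vertices and total capacity $W>0$, and an integer $q\ge1$.}
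\KwOut{A forest in $Q$.}
$a\gets(1+\delta)(N-1)$\;
Choose $I\in\{1,\dots,q^2\}$ and $U\in\{0,\dots,q-1\}$ uniformly and independently\;
Draw $\lfloor(I+U)a\rfloor$ edges independently, each equal to $e$ with probability $c_e/W$\;
Insert the draws in order into empty forests $F_1,F_2,\dots$\;
\Return{$F_I$}\;
\end{algorithm}

There are $O(q^2N)$ draws. Use the position of each draw as its key. By Kruskal's rule, $F_i$ is the minimum spanning forest of the draws that are not in $F_1,\dots,F_{i-1}$. Given the draws, a round therefore takes expected work $O(q^4N)$ and expected depth $q^2$ times a polylogarithm.

\begin{lemma}[Selection is charged to closing]\label{lem:round}
Let $F$ be the forest returned by Algorithm~\ref{alg:round}. Every edge $e$ of $Q$ satisfies
\[
 \Pr[e\in F]\le\frac{ac_e}{W}\left(\Pr[F\text{ closes }e]+\frac2q\right).
\]
\end{lemma}
\begin{proof}
Extend the draws to an infinite sequence independent of $I$ and $U$. Let $\tau_i$ be the number of draws after which $F_i$ first closes $e$, and put $\tau_0=0$. Then $\tau_0\le\tau_1\le\cdots$. Draw $s$ can place $e$ in $F_i$ only if $\tau_{i-1}<s\le\tau_i$. This event is determined by the first $s-1$ draws. Put $K=q^2$ and $t_i=(i+U)a$. Summing over $s\le t_i$ and averaging over $i$ gives
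\begin{equation}\label{eq:exposure}
 \Pr[e\in F]\le\frac{c_e}{WK}\,\E[\Sigma],
 \qquad
 \Sigma=\sum_{i=1}^K\bigl(\min\{\tau_i,t_i\}-\min\{\tau_{i-1},t_i\}\bigr).
\end{equation}

Fix the draws and $U$. Put $x_i=\min\{\tau_i,t_i\}$, so $x_0=0$. We always have $\min\{\tau_{i-1},t_i\}\ge x_{i-1}$. If $\tau_{i-1}>t_i$, then this minimum equals $x_{i-1}+a$. The sum telescopes, and $x_K\le(K+U)a$ gives
\begin{align*}
 \Sigma&\le x_K-a\,\#\{1\le i\le K:\tau_{i-1}>t_i\}\\
 &\le a\bigl(U+\#\{1\le i\le K:\tau_{i-1}\le t_i\}\bigr)\\
 &\le a\bigl(q+\#\{1\le i\le K:\tau_i\le t_i+a\}\bigr).
\end{align*}
The last step shifts the index by one and uses $U+1\le q$.

For fixed draws and fixed $i$, at most one value of $U$ satisfies $t_i<\tau_i\le t_i+a$. Hence $\Pr[\tau_i\le t_i+a]\le\Pr[\tau_i\le t_i]+1/q$. The average of $\Pr[\tau_i\le t_i]$ over $i$ is the probability that $F$ closes $e$. It follows that
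\[
 \E[\Sigma]/K\le a\bigl(q/K+1/q+\Pr[F\text{ closes }e]\bigr).
\]
Substitute this into~\eqref{eq:exposure}.
\end{proof}

\begin{lemma}[Progress]\label{lem:progress}
The edges of $Q$ not closed by $F$ have expected total capacity at most $2^{-\delta}W$.
\end{lemma}
\begin{proof}
Fix $I$ and $U$, and put $t=\lfloor(I+U)a\rfloor$. Let $Y_s$ be the capacity not closed by $F_I$ after $s$ draws. This sequence is nonincreasing. A draw that is not closed by $F_I$ enters one of the first $I$ forests, which hold at most $I(N-1)$ edges in total. Applying this to the first $t+1$ draws gives
\[
 (t+1)\,\E[Y_t]\le\sum_{s=0}^{t}\E[Y_s]\le I(N-1)W .
\]
Since $t+1\ge Ia$, we obtain $\E[Y_t]\le W/(1+\delta)\le2^{-\delta}W$.
\end{proof}

\subsection{Unit Capacities}
Round $j=0,1,\dots$ will always use the parameter
\begin{equation}\label{eq:q}
 q_j=4(j+1)^2/\delta,\qquad\text{so that}\qquad\sum_{j\ge0}2/q_j\le\delta .
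\end{equation}
Let $H$ be a connected multigraph with $M=O(m)$ edges of unit capacity. Run rounds on $H$, contracting each returned forest and deleting loops, until one vertex remains. The forests form a spanning tree $T_H$. The components before each round form a partition of $H$. Let $\hat s$ be the least ratio of these partitions, measured in $H$.

\begin{lemma}\label{lem:unit}
This process takes expected $O(M)$ work and polylogarithmic depth. For every edge $e$ of $H$ and every $s>0$,
\[
 \Pr[e\in T_H\text{ and }\hat s\ge s]\le(1+\delta)^2/s .
\]
\end{lemma}
\begin{proof}
The ratio before round $j$ is determined by earlier rounds. If it is at least $s$ and $e$ is open, Lemma~\ref{lem:round} bounds the conditional probability of selecting $e$ by $(1+\delta)(z_j+2/q_j)/s$. Here $z_j$ is the conditional probability that round $j$ closes $e$. Since $e$ closes once, the expectations of the $z_j$ sum to at most one. Now use~\eqref{eq:q}.

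Let $M_j$ be the number of open edges before round $j$. Lemma~\ref{lem:progress} gives $\E[M_j]\le2^{-\delta j}M$. The quotient has at most $M_j+1$ vertices, so the round takes expected work $O(q_j^4M_j)$. These terms sum to $O(M)$. Round $j$ occurs with probability at most $2^{-\delta j}M$, which gives the depth bound.
\end{proof}

\section{Arbitrary Capacities}\label{sec:weighted}
Let $\ell$ be the least power of two that is at least $20\delta^{-2}\lceil\log(m/\delta)\rceil$, and put $\Lambda=\ell^5$. The first stage reduces the number of vertices to $O(1+m/\Lambda)$. The second stage reduces the remaining problem to Lemma~\ref{lem:unit}.

\subsection{A Reference Tree}\label{sec:reference}
Compute a maximum spanning tree $T_0$, and let $w_1\le\dots\le w_{n-1}$ be its capacities. Let $\bar m$ be the least power of two that is at least $m$. Define
\[
 B=\min\{(\bar m/k)\,w_k:\ k\le n-1\text{ is a power of two}\}.
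\]
Repeated selection finds these $w_k$ in $O(n)$ work, and the products take $O(\log^2m)$ doublings.

\begin{lemma}\label{lem:scale}
We have $B\ge\sigma$. For every $x>0$, at most $4mx/B$ edges of $T_0$ have capacity less than $x$.
\end{lemma}
\begin{proof}
Deleting the $k$ lightest tree edges leaves $k+1$ parts. An edge between two parts covers a deleted edge, so by maximality of $T_0$ its capacity is at most $w_k$. Hence $\sigma\le mw_k/k$.

Suppose $k'\ge1$ tree edges are lighter than $x$. Choose a power of two $k$ with $k'/2<k\le k'$. Then $B\le(\bar m/k)w_k\le4mx/k'$.
\end{proof}

Contract the edges of $T_0$ with capacity greater than $B$, and delete loops. By maximality of $T_0$, every remaining graph edge has capacity at most $B$. We keep the name $T_0$ for the contracted tree. The first stage starts from this quotient.

\subsection{The First Stage}\label{sec:first}
The \emph{volume} of a component is the number of edge endpoints it contains in the starting quotient, counting closed edges as well. A component is \emph{small} if its volume is at most $\Lambda$, and \emph{large} otherwise. There are at most $2m/\Lambda$ large components. An edge is \emph{active} if it is open and has an endpoint in a small component. An inactive edge never becomes active.

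Let $N_j$ be the number of components before round $j$. While
\begin{equation}\label{eq:continue}
 N_j-1\ge\frac{2m}{\delta\Lambda},
\end{equation}
run Algorithm~\ref{alg:round} with parameter $q_j$ on the graph of all components and all active edges, and contract the returned forest.

The \emph{partition of round $j$} consists of the small components and, if there are large components, their union. Exactly the active edges cross it. By~\eqref{eq:continue}, its number $k_j$ of parts satisfies
\begin{equation}\label{eq:parts}
 k_j-1\ge N_j-1-2m/\Lambda\ge(1-\delta)(N_j-1)>0 .
\end{equation}
Let $W_j$ be the active capacity before round $j$, and let $b_j$ be the number of active edges of $T_0$. Set both to zero if the round does not occur.

Split every edge into two \emph{half-edges}, one at each endpoint. Store all half-edges in one array, grouped by vertex in the preorder of $T_0$. This array is never rearranged. A \emph{run} is a maximal interval of positions belonging to one small component.

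\begin{lemma}[Few runs]\label{lem:runs}
We have $\E[b_j]\le4m\,2^{-\delta j/2}$. If round $j$ occurs, then $N_j$ and the number of runs are $O(b_j)$. Round $j$ occurs with probability at most $4\Lambda2^{-\delta j/2}$.
\end{lemma}
\begin{proof}
Initially $W_0\le mB$, so Lemma~\ref{lem:progress} gives $\E[W_j]\le2^{-\delta j}mB$. At most $W_j/x$ active edges have capacity at least $x$. By Lemma~\ref{lem:scale},
\[
 b_j\le W_j/x+4mx/B .
\]
Take expectations with $x=2^{-\delta j/2}B/2$ to obtain the first claim.

Let a small component have $k$ boundary edges in $T_0$. They are all active, and $k\ge1$. Between two consecutive runs of the component, the Euler tour of $T_0$ leaves it and returns. The tour traverses each boundary edge twice, so there are at most $k+1\le2k$ runs. In total there are at most $2b_j$ small components and at most $4b_j$ runs.

By~\eqref{eq:continue}, at least $(1-\delta)N_j$ components are small. Thus $b_j\ge(1-\delta)N_j/2\ge m/\Lambda$ whenever the round occurs. This bounds $N_j$, and Markov's inequality gives the last claim.
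\end{proof}

In particular, the expected number of rounds is $O(\log\Lambda)=O(\log\log m)$.

\subsection{Finding Closed Edges and Drawing Active Ones}\label{sec:implement}
We may assume that $m$ exceeds a constant depending on $\delta$. Smaller inputs can be scanned completely in every round.

\paragraph{Components and block sums.}
Each round stores the map from its components to the next components. Following these maps finds the component of a vertex in round $j$ in $O(j+1)$ time. We keep the runs in array order. After a round, we update the volumes, relabel the runs, discard those of large components, and merge adjacent runs with equal labels. This costs $O(b_j)$ work.

Before each round we delete both half-edges of every edge that lies inside a small component. The undeleted half-edges in runs then belong to active edges, and each active edge has one or two of them. Put
\[
 P_j=\min\{\Lambda,2^{\lfloor\delta j/4\rfloor}\}.
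\]
In round $j$ the array is divided into aligned \emph{blocks} of $P_j$ positions, and each block stores the capacity of its undeleted half-edges. When $P_j$ doubles, we add these sums in pairs.

\paragraph{Fingerprints.}
Give each edge an independent uniform fingerprint in $\{1,\dots,\Lambda^2\}$. Store it at both half-edges, and store zero at a deleted half-edge. A \emph{record} consists of a fingerprint and two integers of size at most $\Lambda$. It has $\beta=O(\log\log m)$ bits. A \emph{chunk} is a word holding $g=\lfloor(\log m)/(8\beta)\rfloor$ records. The fingerprint array is stored in chunks.

A table indexed by two chunks and $O(\beta)$ further bits has $m^{1/4}\log^{O(1)}m$ entries. In $o(m)$ work we can therefore tabulate the operations of numbering the records of a chunk, sorting a chunk, merging two sorted chunks, and listing the repeated nonzero fingerprints in two consecutive sorted chunks.

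\begin{lemma}\label{lem:purge}
The deletions before round $j$ take expected work
\[
 O\bigl(b_j+D_j+m/P_j+m/\sqrt{\log m}\bigr)
\]
and polylogarithmic depth, where $D_j$ is the number of half-edges deleted.
\end{lemma}
\begin{proof}
Group the runs by component and give each small component to one processor. Suppose the component has $k$ runs and volume $v\le\Lambda$. Copy its fingerprints into $\lceil v/g\rceil$ chunks, tagging each with its run number and its offset in that run. Shifts and table lookups do this in $O(k+v/g)$ time.

Sort the records by fingerprint using merge sort on chunks. To merge two sorted sequences, keep one chunk as a buffer. Repeatedly take the next chunk from the sequence with the smaller next record, merge it with the buffer, and output the lower half. The output is at most the new chunk's maximum and at most the old buffer's maximum. These two bounds place it before the rest of both sequences. A merge thus takes constant time per chunk, and the sort takes $O(1+(v/g)\log\Lambda)$ time.

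Scan the sorted chunks and report every record whose nonzero fingerprint is repeated. Its tags give its array position in constant time. Mark all reported half-edges with the current round and component. Delete those whose other half has the same mark. This deletes exactly the required half-edges, whatever the fingerprints are. In particular, the components are independent of the fingerprints. Any other half-edge is reported with probability at most $\Lambda/\Lambda^2$.

The expected total is $O(b_j+D_j+(m/g)\log\Lambda+m/\Lambda)$, and the last two terms are $O(m/\sqrt{\log m})$. Finally, group the deleted half-edges by chunk to clear their fingerprints, and by block to subtract their capacities. This costs $O(D_j+m/g+m/P_j)$. Every sequential task has polylogarithmic length.
\end{proof}

\paragraph{Draws.}
Cut each run into whole blocks and at most two partial blocks, and sum the partial blocks by scanning them. Apply Lemma~\ref{lem:draw} to these $O(m/P_j+b_j)$ pieces. To draw an edge, choose a piece, and scan it with ratio coins to choose an undeleted half-edge in proportion to its capacity. If the other endpoint also lies in a small component, restart with probability $1/2$. Each active edge is then drawn with probability exactly $c_e/W_j$, in expected time $O(P_j+j)$.

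\begin{lemma}\label{lem:first}
The first stage, including construction of its final quotient, takes expected $O(m)$ work and polylogarithmic depth.
\end{lemma}
\begin{proof}
Round $j$ makes $O(q_j^2b_j)$ draws. Including the deletions, pieces, and forests, its expected work is
\[
 O\bigl(q_j^4(P_j+j)\,b_j+D_j+m/P_j+m/\sqrt{\log m}\bigr).
\]
By Lemma~\ref{lem:runs}, the first term has expectation $O(m(j+1)^9\,2^{-\delta j/4})$, and these terms sum to $O(m)$. Also $\sum_jD_j\le2m$ and $m/P_j\le2m\,2^{-\delta j/4}+m/\Lambda$. The terms $m/\Lambda$ and $m/\sqrt{\log m}$ are paid in $O(\log\log m)$ rounds in expectation.

Composing the component maps from last to first labels all vertices in $O(n+\sum_jb_j)$ work. One edge scan then gives the quotient. The depth of round $j$ is a polynomial in $j$ times a polylogarithm, and Lemma~\ref{lem:runs} bounds the probability of reaching it.
\end{proof}

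\subsection{The Second Stage}\label{sec:second}
Let $G_1$ be the quotient after the first stage, with all its open edges. Suppose it has $N\ge2$ vertices, and let $\lambda_1\ge\sigma$ be its minimum cut value. Since~\eqref{eq:continue} fails, $N\le4m/(\delta\Lambda)$. Perform the following steps.
\begin{enumerate}
\item Give each edge the priority $2^{R_e}c_e$, where $R_e$ counts independent fair heads before the first tail. Let $\kappa$ be the least priority in a maximum spanning tree for these priorities.
\item Put $\theta=\ell^2\kappa$. Keep each edge independently with probability $\min\{1,c_e/\theta\}$, and contract a spanning forest $F'$ of the kept edges. Let $W$ be the capacity that remains open. Stop if $W=0$, and report failure if $W>\ell N\theta$.
\item Draw $M=\lceil\ell^2W/\kappa\rceil$ open edges independently in proportion to capacity. Give each draw unit capacity, obtaining a multigraph $H$ on the components of $F'$. Report failure if $H$ is disconnected. Otherwise construct $T_H$ by Lemma~\ref{lem:unit}.
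\end{enumerate}
Step~3 has $M\le N\ell^5=O(m)$, and $M$ is found by binary search. The stage thus takes expected $O(m)$ work and polylogarithmic depth.

Let $\cE$ be the event that $\lambda_1/\ell\le\kappa\le\ell\lambda_1$, that $W\le\ell N\theta$, and that every cut of $H$ has at least $(1-\delta)M/W$ times its original capacity. Conditions on steps that are not needed are omitted. On $\cE$ no failure is reported.

\begin{lemma}\label{lem:second}
Conditional on any outcome of the first stage, $\Pr[\cE]\ge1-\delta$.
\end{lemma}
\begin{proof}
For every positive integer $\alpha$, at most $N^{2\alpha}$ cuts have capacity at most $\alpha\lambda_1$~\cite{KS1996}. Hence at most $(2m)^{4i}$ cuts have capacity in $[i\lambda_1,(i+1)\lambda_1)$. By the choice of $\ell$, the following sum over the cuts of $G_1$ satisfies
\begin{equation}\label{eq:union}
 \sum_S\exp\Bigl(-\frac{\delta^2\ell\,d(S)}{2\lambda_1}\Bigr)
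 \le\sum_{i\ge1}(2m)^{4i}(\delta/m)^{10i}\le\delta/4 .
\end{equation}

An edge has priority at least $x$ with probability between $\min\{1,c_e/(2x)\}$ and $c_e/x$. We have $\kappa\ge x$ exactly when every cut contains such an edge. A fixed minimum cut gives $\Pr[\kappa>\ell\lambda_1]\le1/\ell$. For $x=\lambda_1/\ell$, a cut $S$ contains no such edge with probability at most $\exp(-\ell d(S)/(2\lambda_1))$. Thus $\Pr[\kappa<\lambda_1/\ell]\le\delta/4$ by~\eqref{eq:union}.

For Step~2 we use the sampling argument of Karger, Klein, and Tarjan~\cite{KKT1995}. Examine the edges in a fixed order. Call an edge useful if the edges kept before it do not connect its endpoints. At most $N-1$ useful edges are kept, so the sum of $\min\{1,c_e/\theta\}$ over useful edges has expectation at most $N-1$. An edge that remains open was useful and was not kept, so its capacity is below $\theta$. Hence $\E[W\mid\theta]\le N\theta$, and $\Pr[W>\ell N\theta]\le1/\ell$.

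If $\kappa\le\ell\lambda_1$, a cut $S$ receives a binomial number of draws with mean $Md(S)/W\ge\ell d(S)/\lambda_1$. The Chernoff lower-tail bound and~\eqref{eq:union} show that the last condition of $\cE$ fails with probability at most $\delta/4$. The four probabilities sum to at most $\delta$.
\end{proof}

\section{The Sampling Algorithm and Main Proofs}\label{sec:main}
\begin{algorithm}[ht]
\caption{\textsc{SampleTree}$(G)$}\label{alg:tree}
\KwIn{A connected multigraph with positive capacities.}
\KwOut{A spanning tree $T$.}
Compute $T_0$ and $B$, and contract the edges of $T_0$ heavier than $B$ (Section~\ref{sec:reference})\;
Run rounds on the active edges while~\eqref{eq:continue} holds (Sections~\ref{sec:first} and~\ref{sec:implement})\;
If more than one component remains, construct $F'$ and $T_H$ (Section~\ref{sec:second})\;
If failure was reported, \Return{the maximum spanning tree of $G$}\;
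\Return{the original edges contracted in line 1, in the rounds, in $F'$, and in $T_H$}\;
\end{algorithm}

Each line adds a forest of the current quotient, so the output is a spanning tree. By Section~\ref{sec:weighted}, the algorithm takes expected $O(m)$ work and polylogarithmic depth.

The \emph{recorded partitions} are the partitions of the first-stage rounds and, if $T_H$ is constructed, one partition attaining $\hat s$ in $H$. Let $\cB_s$ be the event that every recorded partition has ratio at least $s$ in $G$.

\begin{lemma}\label{lem:total}
For $\sigma\le s\le2\sigma$ and every edge $e$ with $c_e\le B$,
\[
 \Pr[e\in T\text{ and }\cE\cap\cB_s]\le(1+6\delta)\,c_e/s .
\]
\end{lemma}
\begin{proof}
Line~1 does not select $e$. Let $z$ be the probability that $e$ is closed by the end of the first stage. The partition of round $j$ is determined before that round. If its ratio is at least $s$, then~\eqref{eq:parts} gives $W_j\ge(1-\delta)s(N_j-1)$. Apply Lemma~\ref{lem:round} to the rounds in which this holds and $e$ is active. Since $e$ closes once, \eqref{eq:q} bounds their contribution by
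\[
 \frac{1+\delta}{1-\delta}\,(z+\delta)\,\frac{c_e}{s}.
\]

Now condition on a first stage that leaves $e$ open. On $\cE$ we have $\theta\ge\ell\lambda_1\ge\ell s/2$. The contribution of $F'$ is therefore at most $2c_e/(\ell s)\le\delta c_e/s$.

Condition further on $\kappa$ and $F'$. The expected number of copies of $e$ in $H$ is at most $Mc_e/W$. The capacity across a partition is half a sum of cuts. On $\cE\cap\cB_s$, the recorded partition of $H$ therefore gives $\hat s\ge(1-\delta)Ms/W$. Apply Lemma~\ref{lem:unit} to each copy, conditional on $H$. The contribution of $T_H$ is at most
\[
 \frac{Mc_e}{W}\cdot\frac{(1+\delta)^2\,W}{(1-\delta)Ms}
 =\frac{(1+\delta)^2}{1-\delta}\,\frac{c_e}{s}.
\]
Altogether the coefficient of $c_e/s$ is at most
\[
 \frac{1+\delta}{1-\delta}(z+\delta)+(1-z)\left(\delta+\frac{(1+\delta)^2}{1-\delta}\right)
 \le\frac{(1+\delta)^2}{1-\delta}+\delta+\delta\,\frac{1+\delta}{1-\delta}
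 \le1+6\delta,
\]
where the last inequality uses $\delta\le1/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
The event $\cB_\sigma$ is certain, so Lemma~\ref{lem:total} proves the bound for $c_e\le B$. If $c_e>B$, then $c_e/\sigma>1$ and the bound is trivial. Impose caps that are exceeded with probability at most $\delta$, and remove those outcomes from $\cE$. This can only decrease the probabilities in the theorem, and $\Pr[\cE]\ge1-2\delta\ge1-\varepsilon$.

A capped run must still return a spanning tree. For this default we use any spanning tree computed before the caps start. On one processor, a graph search gives it in worst-case linear time. On the PRAM, this one initial call to the spanning-forest primitive is bounded in expectation, and the worst-case bounds apply to everything after it. If the call is capped as well, the algorithm reports failure on that event, which is also removed from $\cE$. The next two proofs use only the uncapped sampler, so they do not depend on this default.
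\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Take $\varepsilon=1/10$ and fix a minimum cut. Let $Y\ge1$ be the number of edges of $T$ that cross it. By Lemma~\ref{lem:total}, its trivial extension to $c_e>B$, and~\eqref{eq:sigma},
\[
 3\Pr[\cE]-2\Pr[\cE\text{ and }Y\le2]\le\E[Y\mathbf1_{\cE}]\le(1+\varepsilon)\lambda/\sigma\le2.2 .
\]
Since $\Pr[\cE]\ge0.9$, the tree crosses the cut at most twice with probability at least $1/4$. Running Lemma~\ref{lem:fixed} with fresh randomness then finds a minimum cut with overall probability at least $1/40$.

Run $60$ independent trials and return the best cut. They all fail with probability at most $\exp(-3/2)<0.23$. Cap the whole computation, including the connectivity test, so that a cap is exceeded with probability at most $0.1$. The default answer is a single vertex, whose cut is evaluated by one sum. The total failure probability is less than $1/3$.
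\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
Fix an optimal partition with $k$ parts. No edge across it has capacity greater than $\sigma$. This is immediate for $k=2$. For $k\ge3$, merging the two parts joined by such an edge would lower the ratio. Since $B\ge\sigma$, Lemma~\ref{lem:total} applies to all crossing edges. Their total capacity is $(k-1)\sigma$, and $T$ contains at least $k-1$ of them. With $s=(1+\varepsilon)\sigma$, summation gives
\[
 \Pr[\cE\cap\cB_s]\le\frac{1+6\delta}{1+\varepsilon}\le1-\frac{\varepsilon}{2}+3\delta .
\]
Some recorded partition therefore has ratio below $s$ with probability at least $\varepsilon/2-4\delta\ge\varepsilon/4$.

It remains to find the best recorded partition. At each half-edge, note the last round in which it is undeleted and belongs to a run. This is written once per half-edge. An edge is active until the later of its two rounds, so grouping by that round and taking suffix sums gives every $W_j$. The recorded partition of $H$ is evaluated in $G$ by one edge scan. Two ratios are compared by cross-multiplication, using $O(\log m)$ additions. Composing the component maps recovers the best partition. All of this takes expected $O(m)$ work and polylogarithmic depth.

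Repeat $\lceil8/\varepsilon\rceil$ times and keep the best partition. All repetitions fail with probability at most $\exp(-2)<1/6$. Impose caps that are exceeded with probability at most $1/6$, with the partition into single vertices as the default answer.
\end{proof}

\end{document}
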